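\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Th]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\PP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sph}{Sph}

\begin{document}

\title[Measurable Mostow rigidity]{Measurable Mostow rigidity for hyperbolic groups and Fuchsian buildings}
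\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a non-elementary hyperbolic group whose first $\ell^2$-Betti number vanishes and which does not split over a two-ended subgroup. We show that all measure equivalences of $\G$ with itself come from one locally compact group $G$. No integrability is assumed. Consequently the countable groups measure equivalent to $\G$ are, up to finite kernel, exactly the lattices of $G$. This applies to hyperbolic free-by-cyclic groups with fully irreducible monodromy. It also gives Mostow rigidity for all lattices, uniform or not, of the Fuchsian buildings that have a uniform lattice and conformal dimension at least $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorems of Mostow and Prasad, a lattice in the isometry group of a negatively curved symmetric space of dimension at least $3$ determines both the space and its action on it. The same was proved for cocompact lattices of right angled Fuchsian buildings by M. Bourdon \cite{Bo1}, and of all Fuchsian buildings by X. Xie \cite{X1}. Their proofs follow D. Sullivan \cite{S} and start from an equivariant homeomorphism between the ideal boundaries. That homeomorphism comes from a quasi-isometry, which is not available for a general lattice. In this paper we construct it from measure theoretic data alone, for a large class of hyperbolic groups, and we deduce rigidity from it without using any special geometry.

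A \emph{coupling} of two countable groups $\G$ and $\Lambda$ is a nonzero standard measure space $(\Om,m)$ with a measure preserving action of $\G\times\Lambda$, such that each factor acts freely with a fundamental domain of finite measure. The groups are \emph{measure equivalent} if they have a coupling. The basic example is a second countable locally compact group, on which two of its lattices act from the left and from the right. We write $\beta_i(\G)$ for the $\ell^2$-Betti numbers of $\G$.

\begin{Th}\label{main1}
Let $\G$ be a non-elementary hyperbolic group with $\beta_1(\G)=0$ which does not split over a two-ended subgroup. Then there is a locally compact subgroup $G\subset\Homeo(\p\G)$, containing the image of $\G$ as a cocompact lattice, with the following property. A countable group is measure equivalent to $\G$ if and only if it maps with finite kernel onto a lattice of $G$.
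\end{Th}

The kernel of the action of $\G$ on $\p\G$ is finite, and dividing by it changes nothing. Theorem \ref{main1} is a consequence of the following measurable form of Mostow rigidity.

\begin{Th}\label{main}
Let $\G$ be as in Theorem \ref{main1} and act faithfully on $\p\G$. Then $\G$ is a cocompact lattice in a locally compact subgroup $G\subset \Homeo(\p\G)$ such that every coupling $\Om$ of $\G$ with itself admits a measurable map $\Phi:\Om\to G$, unique up to null sets, with $\Phi((\gamma,\lambda)\om)=\lambda\,\Phi(\om)\,\gamma^{-1}$.
\end{Th}

For these groups, then, measure equivalence remembers the large scale geometry.

\begin{Cor}\label{qi}
Let $\G$ be as in Theorem \ref{main1} and let $\Lambda$ be a countable group measure equivalent to $\G$.
\begin{enumerate}
\item If $\Lambda$ is hyperbolic, it is quasi-isometric to $\G$.
\item If $\Lambda$ is torsion free and $\G$ has no proper cocompact action on a rank one symmetric space, then $\Lambda$ is hyperbolic and quasi-isometric to $\G$.
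\item If $\G$ has finite index in its quasi-isometry group, then $\Lambda$ and $\G$ are commensurable up to finite kernels.
\end{enumerate}
\end{Cor}

The hypotheses are much weaker than property (T), and they involve no manifold or Lie structure. For instance $\beta_1(\G)=0$ as soon as $\G$ has an infinite, finitely generated normal subgroup of infinite index \cite{Ga}. So the theorems apply to $F_n\rtimes_\varphi\Z$ for every atoroidal fully irreducible automorphism $\varphi$, since the boundary of this group is a Menger curve \cite{KK}. They also apply to hyperbolic extensions of a closed surface group by a nonabelian free group. (In a splitting over a two-ended group, the normal surface group would act cocompactly on the Bass--Serre tree, and an edge group would map onto a finite index subgroup of the free group.) By B. Farb and L. Mosher \cite{FM}, these extensions satisfy the assumption of Corollary \ref{qi} (3).

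We now return to Fuchsian buildings, as defined in \cite{Bo2}, \cite{X1}.

\begin{Th}\label{fuchs}
Let $\De_1$, $\De_2$ be Fuchsian buildings that admit cocompact lattices, and suppose $\p\De_1$ has conformal dimension at least $2$.
\begin{enumerate}
\item Every countable group measure equivalent to a lattice of $\Aut(\De_1)$ maps with finite kernel onto a lattice of $\Aut(\De_1)$.
\item If a group embeds as a lattice, cocompact or not, in both $\Aut(\De_1)$ and $\Aut(\De_2)$, then there is an equivariant isomorphism $\De_1\to\De_2$.
\end{enumerate}
\end{Th}

We do not treat groups with $\beta_1>0$, and so we say nothing about buildings of conformal dimension less than $2$. The assumption on splittings cannot be dropped from Theorem \ref{main}. Its conclusion forces the outer automorphism group to be finite, while the double of a closed hyperbolic $3$-manifold group along a maximal cyclic subgroup has $\beta_1=0$ and a Dehn twist of infinite order.

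The model for Theorem \ref{main1} is the theorem of A. Furman \cite{Fu} on higher rank lattices, which rests on the work of R. Zimmer \cite{Z}. Y. Kida \cite{Ki} proved the analogue for mapping class groups. Among hyperbolic groups, the closest earlier work is that of U. Bader, A. Furman and R. Sauer \cite{BFS}. They proved the conclusion of Theorem \ref{main} for real hyperbolic lattices in dimension at least $3$, for couplings whose cocycles are \emph{integrable}. They observed that \cite{FH} gives the same for quaternionic and Cayley hyperbolic lattices under square integrability. They left open whether these conditions can be removed, and what happens in the complex hyperbolic case. Theorem \ref{main} answers these questions as a special case (Remark \ref{rankone}).

Here is an outline of the proof of Theorem \ref{main}. A coupling provides a random map from a Cayley graph $X$ of $\G$ to a second copy $Y$, with no control on how it distorts distances. It also provides a random harmonic map $x\mapsto\nu_x$ from $X$ to the probability measures on $\p Y$.

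The main step is to show that $\nu_x$ is close to a Dirac mass for all but finitely many $x$ (Proposition \ref{conc}). Thinness of triangles in $Y$ only gives closeness to a measure with two atoms. The passage from one atom to the other is recorded by an integer $1$-cochain on $X$ whose coboundary has finite support. This cochain is not closed, so the hypothesis $\beta_1(\G)=0$ does not apply to it. However, its coboundary takes only countably many values. Two independent samples of the coupling therefore have the same coboundary with positive probability, and then their difference is closed. It follows that the behavior of the cochain at infinity is not random, and this forces it to be trivial.

Next, since no pair of points disconnects $\p X$, the finite set where $\nu_x$ is not concentrated must branch at most of its points. A finite subset of a hyperbolic graph has few branch points. This shows that every coupling is integrable, with a bound independent of the coupling (Proposition \ref{integr}). Integrability yields a boundary homeomorphism (Proposition \ref{cont}). Finally, the uniformity of the bound makes the convolution powers of a coupling tight, and a limit of their averages is the invariant measure on $G/\G$.

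Section \ref{pre} fixes notation and states three geometric lemmas, whose proofs are postponed to Section \ref{geom}. Section \ref{harm} constructs the measures $\nu_x$. Sections \ref{secconc}, \ref{secint} and \ref{sechom} prove concentration, integrability and continuity, in that order. The results above are deduced in Section \ref{secgroup}.

\section{Hyperbolic groups and couplings}\label{pre}

In this section we set up the objects used throughout. Until Section \ref{appl}, $\G$ is as in Theorem \ref{main}.

\subsection{Visual metrics}

See \cite{GH} for background. Let $X$ be the Cayley graph of $\G$ for a finite symmetric generating set $S$. We identify $X$ with its vertex set $\G$, and edges are oriented. We write $o$ for the identity vertex, $|x-x'|$ for the word metric, $|x|=|x-o|$, and $(a|b)_x$ for the Gromov product. Put $Z=\p X$ and $\overline X=X\cup Z$. Unless we say otherwise, $C$ denotes constants that depend only on $(\G,S)$.

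For a small $\kappa>0$ there are metrics $d_x\le 1$ on $\overline X$, $x\in X$, with $d_{\gamma x}(\gamma a,\gamma b)=d_x(a,b)$ and
\[
C^{-1}e^{-\kappa (a|b)_x}\le d_x(a,b)\le Ce^{-\kappa (a|b)_x}\qquad (a\ne b).
\]
We set $d=d_o$. Balls are closed, and refer to $d$ if no metric is named. A geodesic from $a$ to $b$ has $d$-diameter at most $Cd(a,b)$. Up to a bounded error,
\begin{equation}\label{base}
(a|b)_{x'}=(a|b)_x+|x-x'|-(a|x')_x-(b|x')_x .
\end{equation}
Hence for each $C_1$ there is $C_2$ such that, if $E\subset Z$ has $\diam_xE\le 1/C_2$ and contains a point $\eta$ with $(\eta|x')_x\le C_1$, then
\begin{equation}\label{shrink}
\diam_{x'}E\le C_2\,e^{-\kappa|x-x'|}\diam_xE .
\end{equation}

Let $\cH=\Homeo(Z)$, a Polish group containing $\G$ as a discrete subgroup. The action of $\G$ on distinct triples in $Z$ is proper and cocompact. It has the \emph{convergence property}: a sequence of distinct elements has a subsequence that converges to a constant, locally uniformly off one point.

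Groups with infinitely many ends and cocompact Fuchsian groups have $\beta_1>0$. So by \cite{Bow} and \cite{Sw}, $Z$ is connected and remains connected after removing one or two points. By \cite{BM} it is locally connected.

\begin{Le}\label{conn}
\emph{(1)} If $L\subset Z$ has at most two points, every compact subset of $Z\setminus L$ lies in a compact connected subset of $Z\setminus L$.

\emph{(2)} Let $K\subset Z$ be compact and connected. Every neighborhood $U$ of $K$ in $\overline X$ contains a neighborhood $V$ of $K$ such that any two vertices of $V$ are joined by an edge path in $U$.
\end{Le}

\begin{proof}
(1) holds because $Z\setminus L$ is connected, locally connected and locally compact. For (2), let $V$ be the $t$-neighborhood of $K$. Two vertices of $V$ are joined by a chain of vertices of $V$ with steps at most $3t$. Geodesics between consecutive vertices stay within $Ct$ of $K$.
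\end{proof}

\subsection{Three geometric lemmas}

For $a,b,c\in\overline X$ and $0<r\le1$, let $\alpha^r_x(a,b,c)$ be the smallest of the three mutual $d_x$-distances if the largest is at least $r$, and $0$ otherwise. The first lemma is a form of the fact that triangles have bounded area.

\begin{Le}\label{tripod}
There are $C$, $N$ such that $\sum_{x\in X}\alpha^r_x(a,b,c)\le Cr^{-N}$ for all $a,b,c,r$.
\end{Le}

A vertex $x$ is a \emph{$(j,l)$-branch point} of a set $W\subset X$ if $W$ contains three subsets, of $l$ elements each, at mutual $d_x$-distance at least $1/j$. The second lemma is a version of a lemma of I. Benjamini and O. Schramm \cite{BS}. T. Hutchcroft \cite{Hu} has used that lemma in hyperbolic graphs.

\begin{Le}\label{branch}
For each $j\ge1$ there is $C_j$ such that every finite $W\subset X$ has at most $C_j|W|/l$ $(j,l)$-branch points.
\end{Le}

We fix integers $l_j\ge 2^{j+1}C_j$, and call $x$ a \emph{branch point} of $W$ if it is a $(j,l_j)$-branch point for some $j$. Thus \emph{a finite set $W$ has at most $|W|/2$ branch points}.

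Fix $p\ge1$ with $\sum_xe^{-p\kappa|x|}<\infty$. The \emph{energy} of a map $f:X\to X$ is
\[
\cE(f)=\sum_{\text{edges }(x,x')}d(f(x),f(x'))^p .
\]
It is unchanged when $f$ is precomposed with an element of $\G$. For $\xi\in Z$, let $\Sph(\xi,r)$ be the set of endpoints of the edges that have exactly one endpoint in the ball $B(\xi,r)$. The third lemma is of Courant--Lebesgue type.

\begin{Le}\label{CL}
Given $M,\eps,r_1>0$ there is $r_2>0$ with the following property. If $\cE(f)\le M$ and $\xi\in Z$, then $\diam f(\Sph(\xi,r))\le\eps$ for some $r\in[r_2,r_1]$.
\end{Le}

\subsection{Random walks}

Let $\PP_x$ be the law of the simple random walk $(x_k)$ on $X$ started at $x$. Almost every path converges to a point of $Z$, and the law of this point has no atoms \cite{Ka}. Since $\G$ is nonamenable, $\PP_x(x_k=x')\le\varrho^k$ for some $\varrho<1$. A nonnegative harmonic function $A$ satisfies Harnack's inequality $A(x')\le|S|A(x)$ for adjacent $x,x'$. It also satisfies Doob's inequality $\PP_x(\sup_kA(x_k)\ge t)\le A(x)/t$.

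\subsection{Couplings}

Let $(\Om,m)$ be a coupling of $\G$ with itself. We call the two factors $\G_1$, $\G_2$, and fix fundamental domains $D_1$, $D_2$ for them. Let $\G_1$ act on $X$, and let $\G_2$ act on a second copy $Y$ of $X$. An \emph{equivariant family} is a measurable $\G_1\times\G_2$-equivariant assignment to $\om\in\Om$ of an object built from $X$ and $Y$. For example, a family of maps $f_\om:X\to Y$ is equivariant if $f_{(\gamma,\lambda)\om}=\lambda f_\om\gamma^{-1}$. We often suppress $\om$, and all statements about such families hold for almost every $\om$.

For an equivariant family of functions $k:X\times Y\to[0,\infty]$ we have the \emph{mass transport} identity
\[
\int_{D_1}\sum_{x\in X}k(x,o)\,dm=\int_\Om k(o,o)\,dm=\int_{D_2}\sum_{y\in Y}k(o,y)\,dm .
\]
There is a similar identity for functions on $Y\times Y$, with both outer integrals over $D_1$.

\begin{Le}\label{basic}
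\emph{(1)} Equivariant families of maps $X\to Y$ exist, and their fibers are finite.

\emph{(2)} There is no equivariant family of probability measures on $\p Y$ over an invariant set of positive measure.

\emph{(3)} The only probability measure on $\cH$ invariant under conjugation by $\G$ is the Dirac mass at the identity. Hence there is at most one equivariant family of homeomorphisms $\p X\to\p Y$.
\end{Le}

\begin{proof}
(1) One may prescribe $f_\om(o)$ freely for $\om\in D_2$. By mass transport, $\int_{D_1}|f^{-1}(o)|\,dm=m(D_2)$.

(2) Integrating over $D_1$ would give a nonzero finite $\G_2$-invariant measure on $\p Y$.

(3) Let $\gamma\in\G$ have infinite order, with attracting and repelling points $\gamma^\pm$. By Poincar\'e recurrence, almost every $h\in\cH$ is a limit of $\gamma^nh\gamma^{-n}$ along a sequence $n\to+\infty$. If $h(\gamma^-)\ne\gamma^-$, these maps converge to $\gamma^+$ at every point other than $\gamma^+$, which is absurd. So $h$ fixes the dense set of all points $\gamma^-$. Given two equivariant families $\phi$, $\phi'$, apply this to the law of $\phi^{-1}\phi'$ on $\Om/\G_2$.
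\end{proof}

\section{Harmonic families of measures}\label{harm}

In this section we attach boundary measures to a coupling. The first proposition belongs to the boundary theory of Furstenberg and Zimmer; compare \cite{MMS}. We include a proof of the form we need.

\begin{Prop}\label{nu}
There is an equivariant family of harmonic maps $x\mapsto\nu_x$ from $X$ to the probability measures on $\p Y$. The measures $\nu_x$ have no atoms. Along almost every path, $\nu_{x_k}$ converges weakly to a Dirac mass $\delta_\zeta$, and the law of $\zeta$ under $\PP_x$ is $\nu_x$.
\end{Prop}

\begin{proof}
An equivariant family of maps from $X$ to probability measures on $\p Y$ is determined by its value at $o$ for $\om\in D_2$. These families form a nonempty weak$^*$ compact convex subset of $L^1(D_2,C(Z))^*$. Averaging over neighbors is a continuous affine self-map of this set, so it has a fixed point.

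Let $a(x)$ be the largest mass that $\nu_x$ gives to a point. The function $a$ is subharmonic, and $\int_{D_2}a(x)\,dm$ does not depend on $x$. So $a$ is harmonic. A point of mass $a(x)$ for $\nu_x$ must then have mass $a(x')$ for $\nu_{x'}$, for every neighbor $x'$. If $a>0$, the finite set of such points is therefore independent of $x$, contrary to Lemma \ref{basic} (2).

By martingale convergence, $\nu_{x_k}$ has a weak limit along almost every path, and the mean of this limit under $\PP_x$ is $\nu_x$. Join two independent paths from $o$ into a path $(x_k)_{k\in\Z}$, with limits $\nu_+$ and $\nu_-$. Suppose that $\nu_+$ is not a Dirac mass. Since $\nu_o$ has no atoms, the support of $\nu_++\nu_-$ then has at least three points, almost surely.

Assign to each distinct triple in $\p Y$ the uniform probability measure on its finite set of centers. Integrating against $(\nu_++\nu_-)^3$ gives a finite measure $w$ on $Y$, which is nonzero in the situation just described. Let $f$ be as in Lemma \ref{basic} (1) and fix $R$. The sequence $w(\{y:|y-f(x_k)|\le R\})$ is stationary on the product of $\Om/\G_2$ with the path space. It tends to $0$, because the walk is transient and $f$ has finite fibers. So it vanishes identically, for every $R$. Hence $w=0$, and $\nu_+$ is a Dirac mass.
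\end{proof}

For a Borel set $E\subset\p Y$ we have $\nu_x(E)=\PP_x(\zeta\in E)$. By L\'evy's law, $\nu_{x_k}(E)$ tends to $0$ or $1$ along almost every path.

Let $R(\eps)$ be the set of $x\in X$ such that every union of two $\eps$-balls of $\p Y$ has $\nu_x$-measure less than $1-\eps$.

\begin{Le}\label{two}
For $0<r,\eps\le 1$,
\[
\int_{D_1}\sum_{x\in X}\int\alpha_o^r\,d\nu_x^3\,dm\le Cr^{-N}m(D_2),\qquad
\int_{D_1}|R(\eps)|\,dm\le C\eps^{-N-3}m(D_2).
\]
In particular, every weak limit of $\nu_x$ as $x\to\infty$ is supported on at most two points.
\end{Le}

\begin{proof}
The first inequality is mass transport for $k(x,y)=\int\alpha^r_y\,d\nu_x^3$, combined with Lemma \ref{tripod}. If $x\in R(\eps)$, three independent $\nu_x$-random points are $\eps$-separated with probability at least $\eps^2$. So $\int\alpha_o^\eps\,d\nu_x^3\ge\eps^3$, which gives the second inequality. The last statement follows because all the sets $R(\eps)$ are finite.
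\end{proof}

\section{Concentration at infinity}\label{secconc}

In this section we rule out limits with two atoms.

\begin{Prop}\label{conc}
For almost every $\om$, every weak limit of $\nu_x$ as $x\to\infty$ is a Dirac mass.
\end{Prop}

We attach $2$-cells to $X$ along the relators of a finite presentation, and write $\delta$ for the coboundary operator of this simply connected complex.

\subsection{The use of the first $\ell^2$-Betti number}

Let $\G$ act on a standard probability space $\Sigma$, preserving the measure. We use the von Neumann dimension of equivariant measurable fields of Hilbert spaces over $\Sigma$, as in D. Gaboriau \cite{Ga}. A field of dimension $0$ vanishes almost everywhere. The closure of the image under an equivariant field of bounded operators has dimension at most that of the source, with equality if the operators are injective. The dimension count in the next lemma follows \cite{Ga}, and the pruning argument follows \cite{BLS}.

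\begin{Le}\label{l2}
Let $u_\sigma:X\to\R$ depend measurably on $\sigma\in\Sigma$. Suppose that for almost every $\sigma$ the function $u_\sigma$ has a limit along almost every path, and that
\[
N_\sigma(e):=\sum_{\gamma\in\G}|\delta u_{\gamma\sigma}(\gamma e)|^2<\infty\quad\text{for every edge }e.
\]
Then for almost every $\sigma$ the limit is the same along almost all paths.
\end{Le}

\begin{proof}
We may assume that $\Sigma$ is ergodic. Call $e$ \emph{$t$-good} if $N_\sigma(e)\le t$. This condition is equivariant. By invariance of the measure,
\begin{equation}\label{good}
\int_\Sigma\ \sum_{e\ t\text{-good}}|\delta u_\sigma(e)|^2\,d\sigma\le t|S| .
\end{equation}
Call two vertices \emph{$t$-linked} if they are joined by a path of at most $t$ edges, all $t$-good.

Let $g_1,g_2,g_3$ freely generate a free subgroup of $\G$. The pairs $\{x,xg_i\}$ form a $6$-regular forest. Keep only the $t_0$-linked pairs, with $t_0$ so large that the expected degree exceeds $4$. The mean number of edges per vertex then exceeds $2$. Now delete all vertices of degree at most $2$ together with their edges, and repeat indefinitely. Each deleted vertex accounts for at most two deleted edges. So there remains a nonempty equivariant forest $T$ with all degrees at least $3$. Let $V$ be its vertex set. For $v\in\ell^2(V)$ we have
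\begin{equation}\label{sob}
\|v\|_2\le C\|\delta v\|_{\ell^2(T)} .
\end{equation}

Fix $t\ge t_0$, and let $T^t\supset T$ be the graph on $V$ whose edges are all the $t$-linked pairs. Choose equivariantly a linking path for each such pair. Summation along these paths is a bounded operator from the $\ell^2$ $1$-cochains of $X$ to the $\ell^2$ functions on the edges of $T^t$. Compose it with the quotient map by $\delta\ell^2(V)$, which is closed by \eqref{sob}, and call the result $\rho$. The operator $\rho$ kills $\delta\ell^2(X)$. Since $\beta_1(\G)=0$, it kills every closed $\ell^2$ $1$-cochain.

For $t'\ge t$, call a $2$-cell \emph{bad} if one of its edges is not $t'$-good. Let $W^{t'}$ be the space of $\ell^2$ $1$-cochains whose coboundary is supported on the bad cells. Then
\[
\dim\overline{\rho(W^{t'})}\le\dim (W^{t'}/\ker\delta)\le\dim\ell^2(\text{bad cells}).
\]
The right side is the expected number of bad cells based at $o$, which tends to $0$ as $t'\to\infty$. So the intersection of the spaces $\overline{\rho(W^{t'})}$ is zero. By \eqref{good}, the restriction of $\delta u_\sigma$ to the $t'$-good edges lies in $W^{t'}$. Its image under $\rho$ is the class of $\delta(u_\sigma|_V)$, whatever $t'$ is. Hence this class vanishes. That is, there is $v\in\ell^2(V)$ such that $u_\sigma-v$ is constant on each component of $T^t$.

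The components of $T$ are infinite, so $v$ does not depend on $t$. Any two vertices of $V$ are $t$-linked for large $t$. Thus $u_\sigma-v$ is constant on $V$, and $u_\sigma|_V$ tends to this constant at infinity. By the random ergodic theorem, almost every path visits $V$ infinitely often, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{conc}}

Fix Lipschitz functions $a,b:\p Y\to[0,1]$ whose supports are at distance $r>0$. The map $h=(a,b)$ takes its values in the coordinate axes of $\R^2$. Put
\[
H_\om(x)=\int h\,d\nu_x\in\R^2 ,
\]
and extend $H_\om$ affinely over the edges of $X$. This map is harmonic, and $H_{\gamma\om}(\gamma x)=H_\om(x)$ for $\gamma\in\G_1$. Cochains built from two disjoint boundary sets are familiar in bounded cohomology; see for example \cite{Ha}.

\smallskip\noindent
\emph{Step 1: an integer cochain.}
Cut each $2$-cell into triangles by diagonals, and let $v_0,v_1,v_2$ be the vertices of one of them. Signed area is affine in each vertex. So the signed area of the triangle $(H(v_0),H(v_1),H(v_2))$ is the integral of the signed area of $(h(\eta_0),h(\eta_1),h(\eta_2))$ against $\nu_{v_0}\times\nu_{v_1}\times\nu_{v_2}$. The integrand vanishes unless one $\eta_i$ lies in the support of $a$ and another lies in the support of $b$. It is therefore bounded by a constant times $\alpha^r_o(\eta_0,\eta_1,\eta_2)$. By Harnack's inequality and Lemma \ref{two}, the areas of all these triangles have a finite sum.

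By the Borel--Cantelli lemma and Fubini's theorem, we can fix $z\in[\frac15,\frac14]^2$ with the following properties for almost every $\om$. The point $z$ lies in only finitely many of the triangles and on the image of no edge, and the ray $J=z+\R_+(1,1)$ contains the image of no vertex.

Let $c_\om(e)\in\{0,\pm1\}$ be the algebraic intersection number of $H_\om(e)$ with $J$. The value of $\delta c_\om$ on a $2$-cell is the winding number about $z$ of the image of its boundary. So \emph{$\delta c_\om$ is an integer cochain with finite support.}

\smallskip\noindent
\emph{Step 2: crossing numbers.}
For $t>0$, let $\Om_t$ be the set of $\om$ for which both coordinates of $H_\om(o)$ are at least $t$. Since $\nu_o$ has no atoms, the convergence property shows that its translates by distinct elements of $\G_2$ accumulate only at Dirac masses. Hence
\begin{equation}\label{orb}
\text{almost every $\G_2$-orbit meets $\Om_t$ in a finite set.}
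\end{equation}
If $c_\om(e)\ne0$, then both coordinates of $H_\om$ are at least $1/(5|S|)$ at the endpoints of $e$. So \eqref{orb} gives
\begin{equation}\label{rows}
\#\{\lambda\in\G_2: c_{\lambda\om}(e)\ne0\}<\infty\quad\text{for every edge }e.
\end{equation}

Along almost every path, $H(x_k)$ converges to $h(\zeta)$, which lies on an axis. So the \emph{crossing number} $n_\om=\sum_kc_\om(x_k,x_{k+1})$ is a finite sum. Let $q_\om(x)$ be the probability that two independent paths from $x$ have different crossing numbers. If the image of a path meets $J$, each coordinate of $H$ reaches $\frac15$ along it. By Doob's inequality,
\begin{equation}\label{doob}
q_\om(x)\le 10\min\Big(\int a\,d\nu_x,\int b\,d\nu_x\Big).
\end{equation}

\smallskip\noindent
\emph{Step 3: $q_\om(x)\to0$ as $x\to\infty$.}
By Step 1, $\delta c_\om$ takes countably many values. So, up to a null set, $\Om$ is a countable union of sets $\Om'$ of positive measure on which $\delta c_\om$ is constant, and which meet each $\G_1$-orbit and each $\G_2$-orbit at most once. Fix such a set and identify it with its image in $\Om/\G_2$.

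Let $\Sigma=\Om/\G_2\times\Om/\G_2$, with the normalized product measure and the diagonal action of $\G_1$. For $\sigma=(\om,\om')\in\Om'\times\Om'$ the cochain $c_\om-c_{\om'}$ is closed. Write it as $\delta u_\sigma$ with $u_\sigma(o)=0$. For all other $\sigma$, put $u_\sigma=0$.

We check the hypotheses of Lemma \ref{l2}. For $\om\in\Om$, consider the pairs $(\gamma,\lambda)$ with $(\gamma,\lambda)\om\in\Om'$. Distinct $\gamma$ correspond to distinct $\lambda$, and $c_{(\gamma,\lambda)\om}(\gamma e)=c_{\lambda\om}(e)$. So by \eqref{rows}, the sum $N_\sigma(e)$ has finitely many nonzero terms. Moreover, for $\sigma\in\Om'\times\Om'$, the limit of $u_\sigma$ along a path from $x$ exists and equals $u_\sigma(x)+n_\om-n_{\om'}$.

The lemma shows that $n_\om-n_{\om'}$ is $\PP_x$-almost surely constant. Therefore $q_\om=q_{\om'}$ for almost all pairs in $\Om'\times\Om'$. In other words, there is one function $q$ with $q_\om=q$ for almost all $\om\in\Om'$.

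Suppose $q(x)\ge10t>0$ for infinitely many $x\in X=\G_1$. By \eqref{doob}, the corresponding sets $x^{-1}\Om'$ lie in $\Om_t$. They are pairwise disjoint, and their images in the finite measure space $\Om/\G_2$ all have the same positive measure. So the $\G_2$-orbits that meet infinitely many of them form a set of positive measure. This contradicts \eqref{orb}.

\smallskip\noindent
\emph{Step 4: conclusion.}
Apply Steps 1--3 to a countable family of pairs $(a,b)$ such that any two distinct points $\eta,\eta'$ satisfy $a(\eta)=b(\eta')=1$ for one of the pairs. If the proposition fails at $\om$, Lemma \ref{two} gives vertices $v_i\to\infty$ with $\nu_{v_i}\to t\delta_\eta+(1-t)\delta_{\eta'}$, where $\eta\ne\eta'$ and $0<t<1$. Take the corresponding pair $(a,b)$.

The nonnegative harmonic function $1-\int(a+b)\,d\nu_x$ tends to $0$ along the $v_i$. By Doob's inequality, with probability tending to $1$ the image of a path from $v_i$ stays in the half plane where the sum of the coordinates exceeds $\frac9{10}$. The ray $J$ cuts this half plane into two parts. The image ends in one part if $a(\zeta)>\frac9{10}$, and in the other if $b(\zeta)>\frac9{10}$. The crossing numbers in these two cases differ, and the probabilities of the two cases tend to $t$ and $1-t$. So $\liminf q_\om(v_i)\ge2t(1-t)$, contrary to Step 3. \qed

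\section{Integrability}\label{secint}

In this section we turn Proposition \ref{conc} into an estimate that does not depend on the coupling. Put $\theta=1/(4|S|+4)$.

\subsection{Interfaces must branch}

\begin{Le}\label{wall}
There is $\eps_0>0$ with the following property. Let $A,A'\ge0$ be harmonic functions on $X$ with $A+A'\le1$, each tending to $0$ or $1$ along almost every path. Suppose $A(x),A'(x)\ge\theta/2$ and $A(x)+A'(x)\ge1-\eps_0$. Then $x$ is a branch point of $W=\{A>\theta\}\cap\{A'>\theta\}$.
\end{Le}

\begin{proof}
Otherwise there are counterexamples $A_n,A'_n,W_n$ at $x=o$ with $A_n(o)+A'_n(o)\to1$. Pass to a subsequence so that $|W_n\cap O|$ converges, possibly to $\infty$, for every $O$ in a countable base of $\overline X$. Let $L\subset Z$ be the set of points all of whose basic neighborhoods give the limit $\infty$. Since $o$ is not a branch point of any $W_n$, the set $L$ has at most two points.

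Let $\eps=\theta/10$. By Lemma \ref{conn} (1) there is a compact connected $K\subset Z\setminus L$ which contains the limit of the walk from $o$ with probability more than $1-\eps$. Let $U$ be a compact neighborhood of $K$ in $\overline X$ that misses $L$. There is $l$ with $|W_n\cap U|\le l$ for large $n$. Pass to a subsequence along which these sets converge pointwise, and remove their finite limit from $U$. Now each finite subset of $U$ misses $W_n$ for large $n$.

Take $V\subset U$ from Lemma \ref{conn} (2). Choose $k$ so that $l\sum_{i\ge k}\varrho^i<\eps$, and so that with probability more than $1-\eps$ the walk stays in $V$ from time $k$ on. The vertices $x\in V$ with $|x|\le k$ lie in a finite connected subgraph $U_0\subset U$.

Call a vertex \emph{plain} if it lies outside $W_n$ and $A_n+A'_n\ge\frac12$ there. At a plain vertex, exactly one of $A_n$, $A'_n$ is at most $\theta$. By Harnack's inequality and the choice of $\theta$, it is the same one at two adjacent plain vertices.

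Let $n$ be large. By Harnack's inequality for $1-A_n-A_n'$, all vertices of $U_0$ are plain. Say $A_n\le\theta$ on $U_0$. By Doob's inequality and the choice of $k$, with probability more than $1-3\eps$ the walk is in $U_0$ at time $k$ and visits only plain vertices afterwards. Along such a path $A_n$ stays at most $\theta$, so it tends to $0$. Hence $A_n(o)\le3\eps<\theta/2$, a contradiction.
\end{proof}

For $y\in Y$ and $0<r\le1$, let $T_y(r)$ be the set of $x\in X$ such that every $d_y$-ball of radius $r$ in $\p Y$ has $\nu_x$-measure less than $1-\theta$. These sets are finite by Proposition \ref{conc}.

\begin{Le}\label{spread}
$\int_{D_1}|T_o(r)|\,dm\le Cr^{-N-3}m(D_2)$.
\end{Le}

\begin{proof}
Let $\eps\le\min(\eps_0,\theta/2)$ with $2\eps<r$, and let $x\in T_o(r)\setminus R(\eps)$. There are $\eps$-balls $E,E'$ with $\nu_x(E\cup E')\ge1-\eps$. No $r$-ball contains both of them. So no ball of radius $r-2\eps$ meets both, and in particular they are disjoint. Each has $\nu_x$-measure less than $1-\theta$, so each has measure at least $\theta/2$.

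Apply Lemma \ref{wall} to $A(x')=\nu_{x'}(E)$ and $A'(x')=\nu_{x'}(E')$. The resulting set $W$ lies in $T_o(r-2\eps)$, so $x$ is a branch point of that set. Therefore
\[
|T_o(r)|\le|R(\eps)|+\tfrac12|T_o(r-2\eps)| .
\]
Iterate this with $\eps_k=cr/k^2$, where $c=\min(\eps_0,\theta/2,1/8)$. The radii stay above $r/2$, and $T_o(r/2)$ is finite. So $|T_o(r)|\le\sum_{k\ge1}2^{1-k}|R(\eps_k)|$. Now use Lemma \ref{two}.
\end{proof}

\subsection{The uniform bound}

Choose equivariantly a geodesic between any two vertices. For a map $f:X\to Y$ and an edge $e=(x,x')$, let $f[e]$ be the chosen geodesic from $f(x)$ to $f(x')$.

\begin{Prop}\label{integr}
There is an equivariant family of maps $f:X\to Y$ such that
\[
\sum_{s\in S}\int_{D_2}|f(o)-f(s)|\,dm\le Cm(D_2),\qquad\int_{D_1}\cE(f)\,dm\le Cm(D_2),
\]
and each vertex of $Y$ lies on $f[e]$ for only finitely many edges $e$.
\end{Prop}

\begin{proof}
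We first find a constant $r_0$ such that every $x$ lies in $T_y(r_0)$ for some $y$. Let $t$ be the infimum of the radii of the balls of $\nu_x$-measure at least $1-\theta$. It is positive because $\nu_x$ has no atoms. Take such a ball $B(\eta,2t)$, and let $y$ lie on a ray from $o$ to $\eta$, with $|y|=\lfloor\kappa^{-1}\log(1/t)\rfloor$. All points $\eta'$ of this ball satisfy $(\eta'|o)_y\le C$. A $d_y$-ball of small radius $r_0$ and measure at least $1-\theta$ would meet $B(\eta,2t)$. By \eqref{shrink} its $d$-diameter would be at most $Cr_0t<t$, which is impossible.

So we can choose $f$ equivariantly with $x\in T_{f(x)}(r_0)$ for all $x$.

We claim that for a small constant $r_1$, if $e=(x,x')$ and $y\in f[e]$, then $x$ or $x'$ lies in $T_y(r_1)$. Otherwise there are $d_y$-balls $E$, $E'$ of radius $r_1$ with $\nu_x(E),\nu_{x'}(E')\ge1-\theta$. By Harnack's inequality they have a common point $\eta$. Since $y\in f[e]$, one of $(\eta|f(x))_y$ and $(\eta|f(x'))_y$ is at most $C$, say the first. By \eqref{shrink}, $\diam_{f(x)}E\le Cr_1<r_0$. This contradicts $x\in T_{f(x)}(r_0)$.

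Let $n(y)$ be the number of edges $e$ with $y\in f[e]$. By the claim and Lemma \ref{spread}, $\int_{D_1}n(y)\,dm\le Cm(D_2)$ for every $y$. Mass transport turns this into the first inequality. The second follows from $\cE(f)\le C\sum_ye^{-p\kappa|y|}n(y)$.
\end{proof}

\section{The boundary homeomorphism}\label{sechom}

In this section we show that $f$ extends to a homeomorphism of the boundaries, and we control its modulus of continuity. Let $g:Y\to X$ be given by Proposition \ref{integr} with the roles of $\G_1$ and $\G_2$ exchanged.

\subsection{Continuity}

\begin{Le}\label{inverse}
As the edge $e=(y,y')$ of $Y$ tends to infinity, $\max_{x\in g[e]}d(y,f(x))\to0$. In particular $d(y,fg(y))\to0$ as $y\to\infty$, and by symmetry $d(x,gf(x))\to0$ as $x\to\infty$.
\end{Le}

\begin{proof}
Fix $0<r\le 1$ and put $w(a,b)=\max(d(a,b)-r,0)$. If $g[e]=(v_0,\dots,v_n)$, consider the sequence of pairs
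\[
(y,f(v_0)),\ (y,f(v_1)),\ \dots,\ (y,f(v_n)),\ (y',f(v_n)).
\]
Let $V(e)$ be the total variation of $w$ along it. Two consecutive pairs form a triple $(a,b,b')$, in which $a$ is the common point. We thus attach $n+1$ triples to $e$, equivariantly, and $n$ is integrable over $D_1$. By mass transport and Lemma \ref{tripod}, the sum of $\alpha^r_o(a,b,b')$ over all edges and all their triples is finite.

Since $\cE(f)<\infty$ and each vertex lies on finitely many geodesics $g[e]$, only finitely many edges have a triple with $d(b,b')>r/2$. Suppose $d(b,b')\le r/2$ and $w(a,b)\ne w(a,b')$. Then one of $d(a,b)$, $d(a,b')$ exceeds $r$, and both exceed $r/2$. So
\[
|w(a,b)-w(a,b')|\le d(b,b')=\alpha^r_o(a,b,b').
\]
It follows that $\sum_eV(e)<\infty$.

The function $u(y)=w(y,fg(y))$ satisfies $|u(y)-u(y')|\le V(e)$. As $Y$ has one end, $u$ has a limit at infinity. By Poincar\'e recurrence on $\Om/\G_1$, the distance $|y-fg(y)|$ is bounded on an infinite set, so this limit is $0$. Hence $w(y,f(v_i))\le u(y)+V(e)\to0$. Since $r$ is arbitrary, the lemma follows.
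\end{proof}

\begin{Prop}\label{cont}
The map $f$ extends continuously to $\overline X\to\overline Y$, and its boundary map $\Phi(\om)$ is a homeomorphism.
\end{Prop}

\begin{proof}
Since $f$ has finite fibers, its limit values at boundary points lie in $\p Y$. Suppose $f$ has no limit at some $\xi\in\p X$. By Lemma \ref{CL} there are $r_k\to0$ such that the sets $f(\Sph(\xi,r_k))$ converge to a point $\eta_0$. There are also vertices $v_n\to\xi$ with $f(v_n)\to\eta\ne\eta_0$.

We claim that $f$ tends to $\eta_0$ at every boundary point $\xi'\ne\xi$. Otherwise there are $v'_n\to\xi'$ with $f(v'_n)\to\eta'\ne\eta_0$. By Lemma \ref{conn}, $f(v_n)$ and $f(v'_n)$ are joined by edge paths $P_n$ that tend to infinity and stay at distance at least $\eps>0$ from $\eta_0$. Fix $k$ with $r_k<d(\xi,\xi')$ and $f(\Sph(\xi,r_k))\subset B(\eta_0,\eps/2)$.

The geodesics $g[e]$, $e\subset P_n$, form a path from $gf(v_n)$ to $gf(v'_n)$. By Lemma \ref{inverse} its endpoints converge to $\xi$ and $\xi'$. So for large $n$, some $g[e]$ with $e\subset P_n$ contains a vertex $x\in\Sph(\xi,r_k)$. Then $f(x)$ is at distance at least $\eps/2$ from $e$. This contradicts Lemma \ref{inverse} and proves the claim.

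The claim shows that $\eta_0$ is determined by $f$: it is the limit of $f$ at all boundary points but one. So $\eta_0$ is an equivariant family of points over the set of $\om$ for which $f$ does not extend. By Lemma \ref{basic} (2) this set is null. In the same way $g$ extends continuously, and by Lemma \ref{inverse} the two boundary maps are inverse to each other.
\end{proof}

\subsection{Equicontinuity}

Let $\cS$ be the space of continuous surjections $Z\to Z$. It is closed in $C(Z,Z)$ for the uniform topology.

\begin{Le}\label{equi}
For each $M$ there is a compact $K\subset\cS$ with the following property. If $f:\overline X\to\overline Y$ is continuous, $f(X)\subset Y$, $\cE(f)\le M$, and $\phi=f|_Z$ lies in $\cH$, then $\phi\in K\G$.
\end{Le}

\begin{proof}
Fix distinct $\eta_1,\eta_2,\eta_3\in Z$. After precomposing $f$ with an element of $\G$, we may assume that the points $\phi^{-1}(\eta_i)$ are $3r_1$-separated, for a constant $r_1>0$. We show that the maps so normalized are equicontinuous.

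Let $\eps'$ be less than half the smallest distance between the $\eta_i$. By Lemma \ref{conn} (1) and compactness, there is $\eps>0$ such that for every $\eta$ the set $Z\setminus B(\eta,\eps')$ lies in one component of $Z\setminus B(\eta,\eps)$. Given $\xi\in Z$, choose $r\in[r_2,r_1]$ by Lemma \ref{CL}. Let $Z_0\subset Z$ be the set of accumulation points of $\Sph(\xi,r)$. Then $\phi(Z_0)\subset B(\eta,\eps)$ for some $\eta$.

A point of $Z\setminus Z_0$ has a neighborhood whose vertices lie all inside $B(\xi,r)$ or all outside it, because geodesics between nearby vertices avoid $\Sph(\xi,r)$. This divides $Z\setminus Z_0$ into two open sets. The inner one contains the points at distance less than $r$ from $\xi$, and the outer one contains those at distance more than $r$. By the choice of $\eps$, $\phi$ maps one of the two sets into $B(\eta,\eps')$. It is not the outer set, which contains two of the points $\phi^{-1}(\eta_i)$. So $d(\xi,\xi')<r_2$ implies $d(\phi(\xi),\phi(\xi'))\le2\eps'$.
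\end{proof}

\section{The locally compact group}\label{secgroup}

In this section we prove the results stated in the introduction.

\subsection{Tightness}

A probability measure $\pi$ on $\cH/\G$ lifts to a right $\G$-invariant measure $m_\pi$ on $\cH$, by counting measure on the cosets. Let $\cM$ be the set of $\pi$ for which $m_\pi$ is invariant under inversion. Such a $\pi$ is $\G$-invariant, and $(\cH,m_\pi)$ is a coupling with $m_\pi(D_1)=m_\pi(D_2)=1$. By Lemma \ref{basic} (3), the map $\Phi$ of this coupling is the identity.

\begin{Le}\label{tight}
The family $\cM$ is tight on $\cH/\G$.
\end{Le}

\begin{proof}
Let $\eps>0$. By Propositions \ref{integr} and \ref{cont}, Lemma \ref{equi} and Markov's inequality, there is a compact $K\subset\cS$ with $\pi((K\cap\cH)\G)\ge1-\eps$ for all $\pi\in\cM$. We still have to control the inverses.

The set $K$ is covered by finitely many sets of the form $\{\phi:\phi(t)\in O\}$, where $t$ is a triple and $O$ is a relatively compact open set of distinct triples. As $\G$ acts properly on distinct triples, there is $k$ such that each coset $\G\phi$ meets $K$ in at most $k$ points. Choose $K'$ in the same way as $K$, with $\eps/k$ in place of $\eps$. Put $E=\{\phi\in\cH:\phi^{-1}\notin K'\G\}$.

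By inversion invariance, a fundamental domain for the left action of $\G$ on $E$ has measure at most $\eps/k$. So $m_\pi(K\cap E)\le\eps$, and the set $K''=(K\cap\cH)\setminus E$ satisfies $\pi(K''\G)\ge1-2\eps$.

Let $\phi\in K''$, and write $\phi^{-1}=\psi\lambda$ with $\psi\in K'$ and $\lambda\in\G$. Then $\lambda^{-1}=\phi\psi$ lies in $KK'\cap\G$, which is finite by the convergence property. So $K''$ and its set of inverses are both equicontinuous. Hence $K''$ is relatively compact in $\cH$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{main1}}

The construction of the invariant measure below is the classical argument of Y. Kawada and K. It\^o \cite{KI} for compact groups.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{cont} and Lemma \ref{basic} (3), every coupling has a unique equivariant map $\Phi:\Om\to\cH$. Let $G$ be the closed subgroup of $\cH$ generated by the supports of all the measures $\Phi_*m$. It contains $\G$, and every $\Phi$ takes almost all its values in $G$. It remains to show that $G$ is locally compact and $\G$ is cocompact in it.

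Since $\cH$ is second countable, countably many couplings suffice to generate $G$. A weighted sum of their measures $\Phi_*m$ and of the inverses of these measures gives $\pi\in\cM$ such that the support of $m_\pi$ generates a dense subgroup of $G$.

For $\G$-invariant probability measures on $G/\G$, put $\pi'*\pi''=\int\phi_*\pi''\,d\pi'(\phi\G)$. Its lift is obtained by dividing $m_{\pi'}\times m_{\pi''}$ by the action $(\phi,\psi)\mapsto(\phi\gamma^{-1},\gamma\psi)$ and pushing forward by multiplication. This description shows that the powers $\pi^n$ lie in $\cM$, and that the union of their supports is dense in $G/\G$.

By Lemma \ref{tight}, a subsequence of the averages $\frac1n(\pi+\dots+\pi^n)$ converges weakly to a $\G$-invariant probability measure $\pi_\infty$ on $G/\G$. It satisfies $\pi*\pi_\infty=\pi_\infty=\pi_\infty*\pi$. In particular $\pi_\infty$ has full support.

Let $\chi$ be a bounded continuous function on $G/\G$, and put $h(\phi\G)=\int\chi\,d(\phi_*\pi_\infty)$. Then $h$ is bounded and continuous, and $\int h(\phi z)\,d\pi^n(z)=h(\phi\G)$. Therefore
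\[
\iint|h(\phi z)-h(\phi\G)|^2\,d\pi^n(z)\,d\pi_\infty(\phi\G)=\int h^2\,d(\pi_\infty*\pi^n)-\int h^2\,d\pi_\infty=0 .
\]
By continuity, $h$ is constant. So $\pi_\infty$ is $G$-invariant.

Choose a compact $K\subset G$ with $\pi_\infty(K\G)>\frac12$. For every $\phi\in G$ the sets $\phi K\G$ and $K\G$ meet, so $G=K\G K^{-1}$. A $\sigma$-compact Polish group is locally compact, by Baire's theorem. Since $\G$ acts properly on distinct triples, so does $G=K\G K^{-1}$. Since $\G$ is cocompact on distinct triples, it is cocompact in $G$.
\end{proof}

A unimodular second countable locally compact group $G$ is \emph{taut} if every coupling of $G$ with itself has a unique equivariant map to $G$. We use three results of \cite{BFS}, which extend the method of \cite{Fu}.
\begin{itemize}
\item[(a)] If $\G$ is a lattice in $G$ and every coupling of $\G$ with itself has a unique equivariant map to $G$, then $G$ is taut (Proposition 2.9).
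\item[(b)] A countable group that is measure equivalent to a taut group $G$ maps with finite kernel onto a lattice of $G$ (Theorem 2.1).
\item[(c)] Every isomorphism between two lattices of a taut group is a conjugation (Lemma 1.4).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{main} to the image of $\G$ in $\Homeo(\p\G)$, and then use (a) and (b). Conversely, all lattices of $G$ are measure equivalent, and finite kernels do not affect measure equivalence.
\end{proof}

\subsection{Applications}\label{appl}

We need two facts about $G$. First, every $\phi\in G$ is the boundary map of a quasi-isometry of $\G$. Indeed, write $G=\G K$ with $K$ compact, and send $x\in\G$ to some $x'\in\G$ with $\phi x\in x'K$.

Second, by Lemma \ref{basic} (3), $G$ has no nontrivial compact normal subgroup. It is a nonamenable hyperbolic locally compact group. So it is either totally disconnected or an open subgroup of the isometry group of a rank one symmetric space \cite[Proposition 5.10]{CCMT}.

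\begin{proof}[Proof of Corollary \ref{qi}]
We may assume that $\G$ and $\Lambda$ are lattices in $G$. Suppose $G$ is totally disconnected, and let $U$ be a compact open subgroup. The covolume of $\Lambda$ is proportional to the sum of $|\Lambda\cap\phi U\phi^{-1}|^{-1}$ over the double cosets $\Lambda\phi U$. In (1) and (2) the finite subgroups of $\Lambda$ have bounded order. So there are finitely many double cosets, and $\Lambda$ is cocompact.

If $G$ is not totally disconnected, its symmetric space has dimension at least $3$, since $\p\G$ is not a circle. Nonuniform lattices then contain $\Z^2$ and are not hyperbolic. This proves (1) and (2). In (3), the first fact shows that $\G$ has finite index in $G$, and so does every lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fuchs}]
Let $\G$ be a label-preserving cocompact lattice of $\De_1$. Its boundary is a Menger curve, so it does not split over a two-ended subgroup. We check that $\beta_1(\G)=0$. This computation is known; see \cite{Dy}.

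Let $W$ be the Coxeter group of $\De_1$. Let $q_w$ be the number of chambers over $w\in W$ for the retraction onto an apartment centered at a chamber $c$. Let $\tau$ be the critical exponent of $\sum_wq_w^{-s}$. The conformal dimension of $\p\De_1$ is $1+1/\tau$ \cite{Bo2}, so $\tau\le1$. Let $v$ be the sum of $1/|\G_c|$ over the $\G$-orbits of chambers. A cell corresponding to a finite standard subgroup $W_T$ has dimension $2-|T|$ and lies in $\sum_{w\in W_T}q_w$ chambers. Hence
\[
\beta_2(\G)-\beta_1(\G)=\chi(\G)=v\sum_T\frac{(-1)^{|T|}}{\sum_{w\in W_T}q_w}=\frac{v}{\sum_{w\in W}q_w^{-1}} .
\]
The last equality is Steinberg's formula \cite[Chapter 17]{D} for the parameters $q_w^s$, with $s$ decreasing to $1$. The right side is read as $0$ if the series diverges.

The retraction carries a $2$-cycle $z$ to $z(c)$ times the fundamental cycle of the apartment. By the Cauchy--Schwarz inequality, $\|z\|_2^2\ge z(c)^2\sum_wq_w^{-1}$. So the projection onto the $\ell^2$ $2$-cycles has diagonal entries at most $(\sum_wq_w^{-1})^{-1}$. Thus $\beta_2(\G)\le\chi(\G)$, and $\beta_1(\G)=0$.

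Let $G$ be given by Theorem \ref{main}. The group $\Aut(\De_1)$ is a coupling of $\G$ with itself, and its map $\Phi$ is its faithful action on the boundary. So $\Aut(\De_1)\subset G$. By a theorem of X. Xie \cite{X2}, which extends \cite{BP} and uses the main theorem of \cite{X1}, every quasi-isometry between Fuchsian buildings with cocompact lattices is at bounded distance from an isomorphism. Hence $G=\Aut(\De_1)$, and (1) follows.

In (2), cocompact lattices of $\De_1$ and $\De_2$ are measure equivalent. By Corollary \ref{qi} (1) the buildings are quasi-isometric, and by \cite{X2} they are isomorphic. Now apply (c) to the taut group $\Aut(\De_1)$.
\end{proof}

\begin{remark}\label{rankone}
Let $\G$ be a cocompact lattice in $\Isom(M)$, where $M$ is a negatively curved symmetric space of dimension at least $3$. Then $\beta_1(\G)=0$ \cite{Bor}, and $\p\G$ is a sphere of dimension at least $2$, so Theorem \ref{main} applies. As above, $\Isom(M)\subset G$. So $G$ is an open subgroup of the isometry group of a rank one symmetric space, which is $M$ by Mostow's theorem. Hence $G=\Isom(M)$.
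\end{remark}

\section{Proofs of the geometric lemmas}\label{geom}

In this section we prove Lemmas \ref{tripod}, \ref{branch} and \ref{CL}. They use only the hyperbolicity and bounded geometry of $X$.

\begin{proof}[Proof of Lemma \ref{tripod}]
We may assume that $a,b,c$ are distinct. Let $z$ be a center of a geodesic triangle with these vertices. By tree approximation, the largest of the three Gromov products at $x$ is at least $|x-z|-C$. So $\alpha^r_x(a,b,c)\le Ce^{-\kappa|x-z|}$.

If $\alpha^r_x(a,b,c)\ne0$, then $x$ lies within $t=\kappa^{-1}\log(1/r)+C$ of a vertex $x'$ on one of the sides. Each $x'$ accounts for at most $(|S|+1)^t$ vertices $x$. So the sum is at most
\[
C(|S|+1)^te^{\kappa t}\sum_{x'}e^{-\kappa|x'-z|}\le Cr^{-N}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{branch}]
Here the constants depend on $j$. First let $l=1$. Enumerate $W$ so that each point is as far as possible, for $d$, from the set of its predecessors. Let $r(w)$ be this distance, with $r(w)=\infty$ for the first point. For every $t>0$, each point of $W$ is within $t$ of the set $W_t=\{w:r(w)\ge t\}$.

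Let $x$ be a $(j,1)$-branch point and put $\ell=e^{-\kappa|x|}$. At most one of its three points has a large Gromov product with $o$ at $x$. So two of them, $a$ and $b$, have $(a|o)_x$, $(b|o)_x$ and $(a|b)_x$ bounded. By \eqref{base}, $d(a,x),d(b,x)\le C\ell$ and $d(a,b)\ge\ell/C$.

Put $t=d(a,b)/3$, and approximate $a$ and $b$ within $t$ by points of $W_t$. These two points are distinct. The later one, $w$, satisfies $\ell/C\le r(w)\le C\ell$ and $d(w,x)\le C\ell$. The first condition determines $|x|$ up to a bounded error. The second says that $x$ lies within bounded distance of a geodesic from $o$ to $w$. So each $w$ arises from a bounded number of $x$, which proves the case $l=1$.

In general, keep each point of $W$ independently with probability $1/l$. A $(j,l)$-branch point of $W$ is a $(j,1)$-branch point of the random subset with probability at least $(1-e^{-1})^3$. Now take expectations.
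\end{proof}

\begin{proof}[Proof of Lemma \ref{CL}]
Let $(v_k)$ be a ray from $o$ to $\xi$. Fix $k$, put $\ell=e^{-\kappa k}$, and let $r\in[\ell,2\ell]$. Every $x\in\Sph(\xi,r)$ has $(x|\xi)_o\ge k-C$, and hence $|x|\ge k+|x-v_k|-C$. Let $v$ lie on a geodesic from $v_k$ to $x$, and put $i=|v-v_k|$. Then $(v|x)_o\ge k+i-C$. Also $|d(x,\xi)-r|\le Ce^{-\kappa|x|}$. Together these give
\begin{equation}\label{radius}
|d(v,\xi)-r|\le C\ell e^{-\kappa i}.
\end{equation}

Call an edge $(v,v')$ \emph{heavy} if $d(f(v),f(v'))>\eps/(4(i+1)^2)$, where $i=|v-v_k|$. If $\diam f(\Sph(\xi,r))>\eps$, then some geodesic from $v_k$ to $\Sph(\xi,r)$ contains a heavy edge. By \eqref{radius}, the proportion of $r\in[\ell,2\ell]$ for which this happens is at most
\[
C\eps^{-p}\sum_{(v,v')}e^{-\kappa|v-v_k|}\,(|v-v_k|+1)^{2p}\,d(f(v),f(v'))^p .
\]
For given $v$ and $i$, at most $2i+1$ values of $k$ have $|v-v_k|=i$. So the sum of these proportions over all $k$ is at most $C\eps^{-p}M$. Therefore any run of more than $C\eps^{-p}M$ consecutive values of $k$ contains one for which some $r\in[\ell,2\ell]$ is as required. Start the run at the first $k$ with $2e^{-\kappa k}\le r_1$.
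\end{proof}

\begin{thebibliography}{CCMT}

\bibitem[BFS]{BFS} U. Bader, A. Furman, R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices,} Invent. Math. \textbf{194} (2013), 313--379.

\bibitem[BLS]{BLS} I. Benjamini, R. Lyons, O. Schramm, \emph{Percolation perturbations in potential theory and random walks,} in ``Random walks and discrete potential theory'', Cambridge Univ. Press, 1999, 56--84.

\bibitem[BS]{BS} I. Benjamini, O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs,} Electron. J. Probab. \textbf{6} (2001), no. 23.

\bibitem[BM]{BM} M. Bestvina, G. Mess, \emph{The boundary of negatively curved groups,} J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem[Bor]{Bor} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces,} Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 95--105.

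\bibitem[Bo1]{Bo1} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow,} Geom. Funct. Anal. \textbf{7} (1997), 245--268.

\bibitem[Bo2]{Bo2} M. Bourdon, \emph{Sur les immeubles fuchsiens et leur type de quasi-isom\'etrie,} Ergodic Theory Dynam. Systems \textbf{20} (2000), 343--364.

\bibitem[BP]{BP} M. Bourdon, H. Pajot, \emph{Rigidity of quasi-isometries for some hyperbolic buildings,} Comment. Math. Helv. \textbf{75} (2000), 701--736.

\bibitem[Bow]{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups,} Acta Math. \textbf{180} (1998), 145--186.

\bibitem[CCMT]{CCMT} P.-E. Caprace, Y. de Cornulier, N. Monod, R. Tessera, \emph{Amenable hyperbolic groups,} J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947.

\bibitem[D]{D} M. Davis, \emph{The geometry and topology of Coxeter groups,} Princeton Univ. Press, 2008.

\bibitem[Dy]{Dy} J. Dymara, \emph{Thin buildings,} Geom. Topol. \textbf{10} (2006), 667--694.

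\bibitem[FM]{FM} B. Farb, L. Mosher, \emph{The geometry of surface-by-free groups,} Geom. Funct. Anal. \textbf{12} (2002), 915--963.

\bibitem[FH]{FH} D. Fisher, T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets,} Int. Math. Res. Not. (2006), Art. ID 72405.

\bibitem[Fu]{Fu} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices,} Ann. of Math. \textbf{150} (1999), 1059--1081.

\bibitem[Ga]{Ga} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes,} Publ. Math. IH\'ES \textbf{95} (2002), 93--150.

\bibitem[GH]{GH} \'E. Ghys, P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov,} Progress in Mathematics \textbf{83}, Birkh\"auser, 1990.

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Bounded cohomology and isometry groups of hyperbolic spaces,} J. Eur. Math. Soc. \textbf{10} (2008), 315--349.

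\bibitem[Hu]{Hu} T. Hutchcroft, \emph{Percolation on hyperbolic graphs,} Geom. Funct. Anal. \textbf{29} (2019), 766--810.

\bibitem[Ka]{Ka} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties,} Ann. of Math. \textbf{152} (2000), 659--692.

\bibitem[KK]{KK} M. Kapovich, B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary,} Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000), 647--669.

\bibitem[KI]{KI} Y. Kawada, K. It\^o, \emph{On the probability distribution on a compact group I,} Proc. Phys.-Math. Soc. Japan \textbf{22} (1940), 977--998.

\bibitem[Ki]{Ki} Y. Kida, \emph{Measure equivalence rigidity of the mapping class group,} Ann. of Math. \textbf{171} (2010), 1851--1901.

\bibitem[MMS]{MMS} I. Mineyev, N. Monod, Y. Shalom, \emph{Ideal bicombings for hyperbolic groups and applications,} Topology \textbf{43} (2004), 1319--1344.

\bibitem[S]{S} D. Sullivan, \emph{Discrete conformal groups and measurable dynamics,} Bull. Amer. Math. Soc. \textbf{6} (1982), 57--73.

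\bibitem[Sw]{Sw} G. Swarup, \emph{On the cut point conjecture,} Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996), 98--100.

\bibitem[X1]{X1} X. Xie, \emph{Mostow rigidity for Fuchsian buildings,} arXiv:math/0407394 (2004).

\bibitem[X2]{X2} X. Xie, \emph{Quasi-isometric rigidity of Fuchsian buildings,} Topology \textbf{45} (2006), 101--169.

\bibitem[Z]{Z} R. Zimmer, \emph{Strong rigidity for ergodic actions of semisimple Lie groups,} Ann. of Math. \textbf{112} (1980), 511--529.

\end{thebibliography}
\end{document}
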